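# Every caustic of a point on a convex surface has at least four cusps

Claude

*Autonomous unpublished manuscript*

**Abstract.** Carathéodory showed that the first conjugate locus of a generic point on a convex surface has at least four cusps. We prove the same for the n-th conjugate locus, for every n. The result holds for all Riemannian and Finsler metrics on the two-sphere for which this locus is defined. It follows from a four-cusp theorem for wave fronts on the sphere that counts only cusps of one prescribed Maslov degree.

## 1. Introduction

Let o be a point on a closed surface of positive curvature. For a unit vector θ at o, let rₙ(θ) be the length of the geodesic in direction θ up to its n-th conjugate point. The *n-th caustic* of o is the closed curve

Γₙ(θ) = exp_o(rₙ(θ)θ).

Its velocity is rₙ′(θ) times the unit tangent of the geodesic. Its singular points are therefore the critical points of rₙ, and nondegenerate critical points give ordinary cusps. As usual, we count cusps on the parameter circle.

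### Previous results

- Γ₁ has at least four cusps. Blaschke [Bl] attributes this to Carathéodory (1912), and Waters [W] gave a recent proof. On an ellipsoid, Γ₁ of a non-umbilic point has exactly four, as Jacobi stated and Itoh and Kiyohara proved [IK].
- Arnold [A1, A2] placed the question in symplectic topology and obtained four cusps in perturbative situations. For Γₙ this requires the metric to be close to the round one, with closeness depending on n. Sinclair [Si] studied the higher caustics of ellipsoids numerically.
- Bor and Tabachnikov [BT] proved a billiard analogue. They record the problem for higher caustics on arbitrary convex surfaces as open.
- Chekanov and Pushkar [CP] proved Arnold's four-cusp and four-vertex conjectures for fronts in the plane. Guillermou proved the three-cusp conjecture on the sphere [G1] and sketched a sheaf proof of the planar four-cusp theorem [G2].

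The last group of results does not settle the problem. The planar four-cusp statement is false on the sphere (see [CS]). Moreover, these theorems count all cusps of a front together, while one wave front can have cusps on many different caustics.

### New results

Say that a function r on the circle *has two peaks* if there are cyclically ordered points θ₁, θ₂, θ₃, θ₄ with

max(r(θ₁), r(θ₃)) < min(r(θ₂), r(θ₄)).

Such a function has at least two local minima and two local maxima.

**Theorem A.** *Let S² carry a smooth Riemannian or Finsler metric, not necessarily reversible. Let o ∈ S² and n ≥ 1, and suppose that every geodesic from o has an n-th conjugate point. Then rₙ is constant or has two peaks. Hence Γₙ is a point or has at least four singular points.*

The hypothesis holds for all o and n when the curvature is positive.

The bound is sharp for every n. Multiply the round metric by exp(ε(x₁²−x₂²)/2), so that the curvature is 1 + ε(x₁²−x₂²) + O(ε²). For o the north pole, the Jacobi equation gives

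rₙ = nπ − (3nπ/8) ε cos 2θ + O(ε²) in C².

We do not address the separate conjecture that higher caustics on ellipsoids have *exactly* four cusps [Si].

Let M ⊂ ℝ³ be the unit sphere. Identify its cosphere bundle with the set of orthonormal pairs (x,ν). A *Legendrian knot* Λ is an embedded closed curve θ ↦ (x,ν) with x′·ν = 0, and its *front* is the curve x. With e = x×ν we have

x′ = v e,  ν′ = κ e,  e′ = −v x − κ ν,  (v,κ) ≠ (0,0).  (1)

Call Λ *trivial* if it is Legendrian isotopic to a fibre x = const. Along an isotopy of trivial knots we can write

(v,κ) = ρ (sin φ, cos φ),

with smooth real functions ρ ≠ 0 and φ of (θ,t). We call φ a *phase*. It is unique up to adding a constant in πℤ, and the front is singular exactly where φ ∈ πℤ.

The round geodesic flow is (x,ν) ↦ (x cos t + ν sin t, −x sin t + ν cos t). It adds t to the phase.

**Theorem B.** *Let Λ_t, 0 ≤ t ≤ 1, be an isotopy of trivial Legendrian knots, with a phase satisfying φ(·,0) < 0 < φ(·,1). Then for some t the function φ(·,t) has at least four zeros, counted with multiplicity.*

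The conclusion concerns the single level φ = 0. Cusps on the other levels φ = mπ are allowed and are not counted.

We also obtain the spherical version of the Chekanov–Pushkar four-vertex theorem.

**Corollary C.** *The phase of a trivial Legendrian knot, which is the spherical radius of curvature of its front, is constant or has two peaks.*

### Method

Our argument resembles the scheme that Thorbergsson and Umehara [TU], following Kneser [Kn], use for sextactic points. They take extremal members of a pencil of test curves to force extra contact. They show that the resulting chords of the parameter circle cannot cross, and they conclude from cyclic order.

Their non-crossing axiom comes from Bézout's theorem and needs inscribed curves. A front with many self-intersections has no interior in which to inscribe anything. We work with a sheaf F, and use the pencil of parallels, with extremality measured by a cohomology class of F. Non-crossing then follows from Ext¹(F,F) = 0.

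Several ideas come from Guillermou [G1, G2]: decomposing F on circles, following endomorphisms along Λ, using the rigidity of F, and choosing the moment at which two extremal levels coincide. The main new step is Proposition 3, which controls the Maslov degree and allows F to have full support on the sphere.

## 2. Preparation

### 2.1 General position

Extend the isotopy of Theorem B at both ends by the round flow, reparametrizing time to keep it smooth. We can arrange that φ < −10π at the first time and φ > 10π at the last. This creates no new zeros of φ.

Let f = x₃ be the height function. A *positive* (respectively *negative*) *tangency* is a point of Λ_t where ν is a positive (respectively negative) multiple of ∇f. A point of the front is *simple* if exactly one point of Λ_t lies over it and v ≠ 0 there.

After an arbitrarily C^∞-small perturbation we may assume the following.

- **(G1)** At the first and last times the front avoids the poles, and its tangencies with parallels are quadratic and occur at simple points.
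- **(G2)** Whenever a pole lies on the front, it is a simple point.
- **(G3)** If at some time a parallel carries both a positive and a negative tangency, then it meets the front only at simple points. Moreover, both tangencies are quadratic, and the parallel carries no other tangency.

This is multijet transversality. Contact isotopies move finitely many distinct points of Λ_t, and their tangent lines within the contact planes, independently. So it suffices to count equations.

Condition (G1) is ordinary general position. Failure of (G2) imposes three equations on (θ,t), or four on (θ₁,θ₂,t). The hypothesis of (G3) imposes three equations on (θ₊,θ₋,t). Each further point on the same parallel adds one unknown and one equation, and each forbidden degeneracy adds one more equation.

We will prove that, under (G1)–(G3), some φ(·,t) takes alternating signs at four points. Letting the perturbation tend to zero and applying Rolle's theorem then gives Theorem B.

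### 2.2 Standard facts about sheaves

We work in bounded derived categories of sheaves of vector spaces over k = ℂ. We write SS for the microsupport [KS].

Prefix to our isotopy one that starts at a fibre, and continue φ along it. The round flow for time mπ takes fibres to fibres. We may therefore assume that the whole isotopy begins with a short stretch of round flow passing through a fibre at which φ = 0. The prefix is used only in this subsection.

**(F1) Quantization.** Extend the isotopy to a contact isotopy. By [GKS, §3], this is quantized by a family of autoequivalences of the derived category that move microsupports accordingly. Apply them to the skyscraper sheaf of the chosen fibre. We get a sheaf 𝓕 on M × I, where I is the time interval, whose slices F_t have these properties:

- Off the zero section, SS(F_t) is the cone over Λ_t. The sheaves 𝓕 and F_t are simple, that is, of microlocal rank one.
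- RHom(F_t,F_t) = k. In particular **Ext¹(F_t,F_t) = 0**.
- RΓ(M×I; 𝓕) ≅ RΓ(M; F_t) ≅ k, in degree 0. We fix a generator α.
- There is a constant K such that |τ| ≤ K|ξ| for all (x,t;ξ,τ) ∈ SS(𝓕).

The stalks are finite dimensional, since they vanish somewhere and change by one dimension across the front. At a fixed time we write F and Λ.

**(F2) Characters.** Simplicity gives μhom(F,F) = k_Λ off the zero section; see [KS, §§6.1, 7.5] and [G1, §2]. Thus an endomorphism u of F over an open set U defines a locally constant function λ ↦ χ_λ(u) on the part of Λ over U. Each χ_λ is a unital algebra homomorphism. The image of an idempotent u has microsupport {χ(u) = 1} off the zero section.

**(F3) Local form.** Take a disc that the front cuts in two along one arc of simple points. Let Z be the closed half into which ν points, and U its complement. On this disc F is the sum of a constant complex and one of

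k_Z[μ] or k_U[μ+1].

The number χ(u) is the diagonal entry of u on this last summand. The integer μ is the Maslov potential, and

μ = ⌊φ/π⌋ + 1.  (2)

Indeed, along a path in SS(𝓕) the shift of a simple sheaf changes by the Maslov index [KS, §7.5]. Since φ is the angle between Λ_t and the fibre in the contact plane, this index counts the signed passages of φ through πℤ. The initial stretch fixes the sign and the constant. There F_t is the constant sheaf on a closed disc when φ < 0, and the constant sheaf on an open disc shifted by [2] when φ > 0 [GKS, §3].

**(F4) Morse theory** [KS, Cor. 5.4.19 and §7.5]. For −1 < c < 1, the complex RΓ({f ≤ c}; F) changes only at levels carrying a positive tangency. A quadratic positive tangency at a simple point contributes a one-dimensional relative group, in degree −μ or 1−μ. The same holds for {f ≥ c} and negative tangencies.

**(F5) Circles.** Call an embedded circle S ⊂ M *transverse* if it meets the front transversally and only at simple points. On a suitable collar of S, the sheaf F is pulled back from F|_S [KS, Prop. 5.4.5]. Hence endomorphisms of F|_S extend uniquely to the collar. An endomorphism over a closed disc bounded by S will mean one over the disc together with this collar.

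By the classification of constructible sheaves on the circle [G1], F|_S is a finite direct sum of shifted indecomposable local systems and *bars*. A bar is the direct image of k_T[j] under the covering ℝ → S, where T is a bounded interval. The Krull–Schmidt theorem holds.

The two ends of a bar are two distinct points of Λ over S. We call this pair its *chord*. By (F3), a closed end has μ = j and an open end has μ = j−1. Closed, open and half-open bars have cohomology k[j], k[j−1] and 0 respectively. Therefore:

if a bar has nonzero cohomology in degree −m, both its ends have μ = m.  (3)

## 3. Non-crossing chords

Let S be a transverse circle bounding closed discs D and E. Mayer–Vietoris gives an exact sequence

k = End(F) → End(F|_D) ⊕ End(F|_E) → End(F|_S) → Ext¹(F,F) = 0.

So these algebras are finite dimensional, and every u ∈ End(F|_S) can be written

u = u_D|_S − u_E|_S.

Define a function û on Λ, away from the points over S, to be χ(u_D) over D and χ(u_E) over E. It is locally constant. At a point λ over S, its value on the D side minus its value on the E side equals χ_λ(u).

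**Lemma 1.**

(a) *If u projects onto a shifted local system, then û is constant.*

(b) *If u projects onto a bar, then û is constant on each of the two arcs into which the chord divides Λ, and the two values differ by 1. For either arc A there is an idempotent p ∈ End(F|_D) with χ(p) = 1_A over the interior of D.*

(c) *Every local system occurring as a shifted summand of F|_S is constant.*

*Proof.* In (a) the function û has no jumps. In (b) it jumps by 1 at the two ends of the bar and nowhere else.

In case (b), for a suitable sign and scalar γ, the endomorphism p′ = ±(u_D − γ) therefore has χ(p′) = 1_A. Let p be its spectral idempotent for the eigenvalue 1. We can write p = Q(p′) for a polynomial Q with Q(0) = 0 and Q(1) = 1. Thus χ(p) = 1_A.

For (c), suppose that u projects onto L[j], where L is an indecomposable nonconstant local system. Modulo its radical, End(F|_S) is a product of matrix algebras, one for each isomorphism class of indecomposable summands. Let tr be the trace in the factor belonging to L[j]. Then tr(u) = 1. Also, tr vanishes on nilpotent endomorphisms and on those factoring through a constant complex.

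By (a), we may subtract one scalar from both u_D and u_E so that χ(u_D) = χ(u_E) = 0. Fitting's lemma gives an idempotent ε, a polynomial in u_D without constant term, such that u_D(1−ε) is nilpotent. Since χ(ε) = 0, the image of ε has microsupport in the zero section. It is therefore a constant complex on the disc. Hence tr(u_D|_S) = 0. Likewise tr(u_E|_S) = 0, contradicting tr(u) = 1. ∎

Part (b) is analogous to the non-crossing axiom (I2) of [TU]. The endomorphism algebra of any other bar is local, so χ(u_D) has the same value at its two ends. Those ends thus lie on the same side of the first chord.

## 4. A doubly extremal parallel

With c ranging over (−1,1), define

a(t) = inf {c : α ≠ 0 in H⁰({f ≤ c}; F_t)},

b(t) = sup {c : α ≠ 0 in H⁰({f ≥ c}; F_t)}.

We use the conventions inf ∅ = 1 and sup ∅ = −1.

**Lemma 2.** *At some time, a(t) = b(t) ∈ (−1,1).*

*Proof.* **Continuity.** Fix K′ > K and let Z = {(x,t) : f(x) + K′t ≤ c}. Since |df| ≤ 1, the boundary of Z is noncharacteristic for 𝓕. By the estimates of [KS, §5.4], every covector in SS(𝓕_Z) has the form (ξ,τ) − σ(df,K′), with (ξ,τ) ∈ SS(𝓕) and σ ≥ 0. If its M-component vanishes, its time component is at most σ(K−K′) ≤ 0.

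The direct image P of 𝓕_Z on the time axis therefore has SS(P) ⊂ {τ ≤ 0}. By the microlocal Morse lemma, RΓ([t,t′]; P) → P_t is an isomorphism for t ≤ t′. So if α vanishes on the slice of Z at time t, it vanishes on the slice at time t′. This gives a(t′) ≥ a(t) − K′(t′−t).

Reversing time shows that a is Lipschitz. The same argument applies to b.

**The first and last times.** Let V₋ and V₊ be the stalks at the south and north poles. For small ε consider the restrictions

RΓ(M;F) → RΓ({f ≤ 1−ε}; F) → V₋.

The fibre of the first map is V₊[−2]. The fibre of the second is built from the groups in (F4).

At the first time those groups lie in degrees ≥ 10. By (F3), applied along a path between the poles, V₋ and V₊ have the same cohomology in degrees ≤ 2. Let j be the lowest degree in which V₋ has cohomology, with j = ∞ if there is none. Then Hⁱ(M;F) ≅ Hⁱ(V₋) for i ≤ min(j,0). This forces j ≥ 0 and H⁰(M;F) ≅ H⁰(V₋). So α has nonzero germ at the south pole, and a = −1 ≤ b.

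At the last time the groups in (F4) lie in degrees ≤ −10, and V₋ and V₊ have the same cohomology in degrees ≥ −2. Thus Hⁱ({f ≤ c};F) ≅ Hⁱ(V₋) for i ≥ 0 and every noncritical c < 1. Suppose that the top degree j of V₋ is nonnegative. Then Hʲ(V₊) ≠ 0 injects into H^{j+2}(M;F) = 0, which is absurd. Hence H⁰({f ≤ c};F) = 0 for all such c, and a = 1 ≥ b.

By continuity, a = b at some time.

**The common value is not ±1.** If a = b = −1, then α has nonzero germ at the south pole and zero germ at every other point. By (G2) and (F3), the cohomology sheaf ℋ⁰F is constant along some arc through the pole. This is a contradiction. The north pole is treated in the same way. ∎

## 5. Four alternating points

**Proposition 3.** *If a(t) = b(t) = c ∈ (−1,1), then φ(·,t) takes alternating signs at four cyclically ordered points.*

*Proof.* By (F4), the parallel f = c carries a positive tangency λ₊ and a negative tangency λ₋. So (G3) applies to it.

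### Step 0. Two perturbations of the parallel

Take coordinates (s,y) near the parallel, with y = f − c, in which the transverse branches of the front are segments s = const.

Choose small open arcs J₊ and J₋ around the s-coordinates of the two tangencies. Their closures should be disjoint and should avoid the transverse branches. Choose smooth functions ψ_±(s) ∈ [0,1], positive exactly on J_± and equal to 1 near the corresponding tangency. Take η > 0 so small that, within |y| ≤ η, each tangent branch lies over the interior of the corresponding set {ψ_± = 1}.

Define closed discs, each containing everything south of the annulus:

D₀ = {y ≤ −η},  D_± = {y ≤ −η + 2ηψ_±(s)},  D₁ = D₊ ∪ D₋.

Let E₀, E_± and E₁ be the closures of their complements. All four boundaries are transverse circles. Put

C_± = ∂D_±,  B_± = D_± ∖ D₀,  B′_± = E₀ ∖ E_±.

We claim:

> **(∗)** RΓ_c(B₋;F) = RΓ_c(B′₊;F) = 0. The complexes RΓ_c(B₊;F) and RΓ_c(B′₋;F) are one dimensional. An endomorphism of F defined near the closure of B₊, respectively B′₋, acts on them by its character at λ₊, respectively λ₋.

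To check this, use (F3). Constant complexes contribute nothing, because each of the four sets is a union of half-open vertical segments. So it suffices to treat k_Z.

In B₋ and B′₊, either the part in Z or its complement is again a union of half-open vertical segments. This gives zero. In B₊ and B′₋, the part in Z is a compact disc or the complement of an open disc. This gives dimension one, and an endomorphism acts through its diagonal entry. This proves (∗).

The sets {f ≤ c+η} ∖ D₁ and E₁ ∖ {f ≥ c+η} are unions of half-open vertical segments along which F is constant. Their compactly supported cohomology also vanishes. Together with a = b = c and (∗), this gives

α vanishes on D₀, D₋, E₁, E₋, and is nonzero on D₁, D₊, E₀, E₊.  (4)

### Step 1. A chord with φ < 0 at both ends separates λ₊ from λ₋

First, α is nonzero on C₊. Otherwise α|_{D₊} and the zero class on E₊ would glue to a global class. By (4), no multiple of α is nonzero on D₊ and zero on E₊.

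Since α vanishes on D₀, its restriction to D₊ comes from H⁰_c(B₊;F). By (∗),

g α|_{D₊} = χ_{λ₊}(g) α|_{D₊} for every g ∈ End(F|_{D₊}).  (5)

Similarly E₊ ∖ E₁ = B′₋, so End(F|_{E₊}) acts on α|_{E₊} through χ_{λ₋}. Writing u ∈ End(F|_{C₊}) as in §3, we obtain

u α|_{C₊} = (û(λ₊) − û(λ₋)) α|_{C₊}.

Decompose F|_{C₊}, and choose a summand whose projector u does not kill α|_{C₊}. Then û(λ₊) ≠ û(λ₋). By Lemma 1, the summand is a bar whose chord separates λ₊ from λ₋. It has cohomology in degree 0. By (3) and (2), φ < 0 at both its ends.

### Step 2. A chord with φ > 0 at both ends separates λ₊ from λ₋

Since α vanishes on D₋ and E₋, the Mayer–Vietoris map

δ : H⁻¹(C₋;F) → H⁰(M;F)

is onto. Up to sign, δ is the connecting map of the pair (D₋,C₋) followed by

ι : H⁰_c(int D₋;F) → H⁰(M;F).

The map ι kills the image of H⁰_c(int D₀;F), because α is nonzero on E₀. Since int D₋ ∖ int D₀ = B′₋, claim (∗) gives

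ι(gz) = χ_{λ₋}(g) ι(z) for every g ∈ End(F|_{D₋}).  (6)

The same argument applies to E₋ with the character χ_{λ₊}, because int E₋ ∖ int E₁ = B₊ and α is nonzero on D₁. Hence, for u ∈ End(F|_{C₋}),

δ ∘ u = (û(λ₋) − û(λ₊)) δ.

Choose a summand whose projector u has δ ∘ u ≠ 0. As before, it is a bar whose chord separates λ₊ from λ₋. It has cohomology in degree −1, so φ > 0 at both its ends.

### Step 3. Consequences of non-alternation

Suppose that the proposition fails. Then the chord of Step 1 bounds an arc A on which φ ≤ 0. Likewise the chord of Step 2 bounds an arc A′ on which φ ≥ 0.

Each of these arcs contains exactly one of λ₊ and λ₋. At these two points φ ≠ 0, by (G3). So φ(λ₊) and φ(λ₋) have opposite signs. Replacing f by −f and repeating the construction if necessary, we may assume φ(λ₊) < 0 < φ(λ₋). Then λ₊ ∈ A and λ₋ ∈ A′.

Lemma 1(b) gives idempotents

p ∈ End(F|_{D₊}) with χ(p) = 1_A,  q ∈ End(F|_{D₋}) with χ(q) = 1_{A′}.

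Let W and W′ be their respective images. Put S = ∂D₀, and let

J = J₋ × {−η} = S ∩ int D₋ = C₊ ∩ int D₋.

Choose z ∈ H⁰_c(int D₋;F) with ι(z) = α. By (6) we may replace z by qz. Its restriction to J is then a class z_J ∈ H⁰_c(J;W′).

The extension of z_J by zero to S is α|_S, which vanishes by (4). Its extension by zero to C₊ is α|_{C₊}. This class is nonzero, and p fixes it by (5). Consequently

z_J maps to 0 in H⁰(S;W′), and p z_J ≠ 0.  (7)

### Step 4. The contradiction

Both W|_S and W′|_S are summands of F|_S. The ends of the bars of W|_S have μ ≤ 0, and those of W′|_S have μ ≥ 1. By (F5) and Lemma 1(c), their cohomology sheaves on S have the following form:

- ℋ⁰W′ is constant.
- ℋ⁻¹W′ is the sum of a constant sheaf L and closed bars.
- ℋ⁻¹W is the sum of a constant sheaf and open bars.

A constant sheaf has no nonzero compactly supported section on the open arc J. Hence H⁰_c(J;W′) = H¹_c(J;ℋ⁻¹W′).

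The map H¹_c(J;L) → H¹(S;L) is an isomorphism, and H¹(S;ℋ⁻¹W′) injects into H⁰(S;W′). By the first half of (7), the L-component of z_J is therefore zero. So z_J comes entirely from the closed bars.

Every morphism from a closed bar to ℋ⁻¹W is zero. Indeed, by adjunction it is a compactly supported section of the pullback of ℋ⁻¹W to ℝ. That pullback is a locally finite sum of constant sheaves on open intervals or on ℝ, so it has no nonzero such section.

Thus the map ℋ⁻¹W′ → ℋ⁻¹W induced by p kills the closed bars. It follows that p z_J = 0, contradicting (7). ∎

Lemma 2, Proposition 3 and the limiting argument of §2.1 prove **Theorem B**. ∎

## 6. From fronts to caustics

The next statement removes the multiplicities from Theorem B in the case we need.

**Proposition 4.** *In Theorem B, suppose that {φ = 0} is the graph t = r(θ) of a smooth function, and that ∂_tφ > 0 along it. Then r is constant or has two peaks.*

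*Proof.* Suppose that neither holds. Then r is weakly monotone on each of the two arcs joining a global minimum to a global maximum. Indeed, a failure of monotonicity, together with these two points, would give two peaks.

Choose a Morse function g whose only critical points are a minimum and a maximum at these same two points. For every ε > 0, the function r_ε = r + εg is Morse with exactly two critical points. We construct an isotopy whose phase vanishes exactly on the graph of r_ε.

For t ∈ r(S¹), the function φ(·,t) vanishes somewhere but not everywhere. Hence v(·,t) ≢ 0. Choose a cutoff β(t) equal to 1 near r(S¹), with compact support in the set of t ∈ (0,1) where v(·,t) ≢ 0. Put

(ṽ,κ̃)(θ,t) = (v,κ)(θ, t − εg(θ)β(t)).

For w ∈ ℝ³ define

v^w = ṽ (1 − v⟨w,ν⟩),  κ^w = κ̃ + ⟨w,x⟩,

where v, x and ν belong to the original isotopy at (θ,t).

Solve (1) with these coefficients and with the original frame at θ = 0. The solution closes up exactly when its monodromy in SO(3) is the identity. This holds at ε = 0, w = 0.

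The angular velocity of the frame in (1) is κx − vν. So the derivative of the monodromy with respect to w at ε = 0, w = 0 is the symmetric operator

w ↦ ∫ (⟨w,x⟩x + v²⟨w,ν⟩ν) dθ.

It is positive definite. A vector in its kernel satisfies ⟨w,x⟩ ≡ 0 and v⟨w,ν⟩ ≡ 0. At a point where v ≠ 0, it is thus orthogonal to x, to ν and to x′ = ve.

The implicit function theorem gives a smooth w(t,ε) that closes up the curves, with w = 0 when ε = 0 or β(t) = 0. For small ε we obtain an isotopy of embedded Legendrian knots, close to the original and with the same ends.

Now v^w is a positive multiple of ṽ. The new phase therefore vanishes exactly on t = r_ε(θ). Near that graph it is a nonvanishing smooth multiple of t − r_ε(θ). At each time it has at most two zeros counted with multiplicity, contradicting Theorem B. ∎

**Proof of Theorem A.** Identify the surface with M by a diffeomorphism. Let H(x,ξ) be the dual norm of the metric. Its Hamiltonian flow commutes with positive dilations, so it defines a contact flow on the cosphere bundle.

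Let Λ_t be the image of the fibre over o, with phase normalized by φ(·,0) = 0. The front is x(θ,t) = exp_o(tθ), and x′ = ve is the corresponding Jacobi field. The conjugate times are thus the t > 0 with φ(θ,t) ∈ πℤ.

In canonical coordinates, ∂_t x = H_ξ. At a zero of x′ this gives ∂_t x′ = H_{ξξ} ξ′. Write ξ = hν with h > 0. Homogeneity gives H_{ξξ}ν = 0, and so

∂_t v = hκ H_{ξξ}(e,e).

At such a point we also have ∂_t v = κ ∂_tφ and κ ≠ 0. Strong convexity of the norm now yields

∂_tφ = h H_{ξξ}(e,e) > 0 whenever φ ∈ πℤ.

Hence φ(θ,·) crosses each multiple of π at most once, and always upwards. The set {φ = nπ} is therefore exactly the graph of rₙ, which is smooth by the implicit function theorem. Apply Proposition 4 to the phase φ − nπ on an interval [0,T] with T > max rₙ. ∎

**Proof of Corollary C.** Under the round flow the phase is φ(θ) + t. Apply Proposition 4 on an interval [−T,T] with T > max |φ| and r = −φ. ∎
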